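\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ui}{\underline{i}}
\newcommand{\uc}{\underline{c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Schur Algebras inside Quiver Hecke Algebras of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$ and every field we construct an irreducible module $Z$ for the quiver Hecke algebra of type $A_{3k-1}$ whose $n$th induction power is governed, for all $n$, by the Schur algebra $S(k,n)$. Thus a single finite Dynkin diagram carries all irreducible characters and decomposition numbers of $GL_k$, in all characteristics. It follows that the Kleshchev--Ram conjecture fails at every prime for every simply-laced diagram other than $A_1,\dots,A_4$. In characteristic zero we obtain a Jacobi--Trudi formula for a family of dual canonical basis vectors, and counterexamples to a conjecture of Chari, Moura and Young on prime modules.
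\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The irreducible modules of the quiver Hecke algebra \cite{KL,Ro} of a finite Dynkin diagram $\Gamma$ are indexed by good words. Kleshchev and Ram \cite{KR2} realized each of them as the head of a product of cuspidal modules. Hill, Melvin and Mondragon \cite{HMM} completed the construction of the cuspidal modules, over any field and in every finite type. The problem that remains is to find the irreducible characters. For simply-laced $\Gamma$ in characteristic zero they form the dual canonical basis \cite{VV}, and Kleshchev and Ram conjectured that they do not depend on the characteristic \cite[Conjecture 7.3]{KR2}.

Williamson \cite{Wi} disproved this. He found a counterexample in type $A_5$ for $p=2$, using the singularity of Kashiwara and Saito \cite{KS}, and counterexamples for every $p$ in diagrams whose rank grows with $p$. In the other direction, McNamara \cite{Mc} proved that the modules attached to cluster monomials stay irreducible modulo every prime. These results leave two questions. For a fixed diagram, is the conjecture true when $p$ is large? And what are the modular characters when it is false?

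\subsection{}
We show that the answer to the first question is no, because a fixed diagram already contains the modular representation theory of a general linear group. Let $\Gamma=A_{3k-1}$ and
\[
\beta=\sum_{i=1}^{3k-1}\min(i,k,3k-i)\,\alpha_i .
\]
Over any field $\F$ we construct an irreducible $H(\beta)$-module $Z$ with the following property (Theorem \ref{T:typeA}).
\begin{quote}
\emph{For every $n$, the image of $H(n\beta)$ in $\End_\F(Z^{\circ n})$ is Morita equivalent to the Schur algebra $S_\F(k,n)$, and $Z^{\circ n}$ corresponds to the tensor space $(\F^k)^{\otimes n}$.}
\end{quote}
The same holds with $k=2$ for the highest root of $D_4$ (Theorem \ref{T:typeD}).

We then determine all irreducible $H(n\beta)$-modules whose words begin and end with $k$ or $2k$. Their characters come from the irreducible characters of $GL_k(\overline\F)$ by an explicit substitution (Theorem \ref{T:simples}). There are three consequences.
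\begin{enumerate}
\item Every decomposition number of $GL_k$ is a decomposition number in type $A_{3k-1}$. For simply-laced $\Gamma$ and any prime $p$, the Kleshchev--Ram conjecture holds exactly when $\Gamma=A_r$ with $r\le4$ (\S\ref{SS:decomp}).
\item A family of dual canonical basis vectors in type $A_{3k-1}$ is given by Jacobi--Trudi determinants and multiplies by the Littlewood--Richardson rule (\S\ref{SS:canonical}).
\item Prime irreducible modules can have arbitrarily large spaces of self-extensions. This disproves the conjecture of \cite{CMY} that, for a quantum affine algebra, such a space is one-dimensional (\S\ref{SS:prime}).
\end{enumerate}
The conjecture of Kleshchev and Ram also concerns diagrams that are not simply-laced. Our examples refute it at every prime in types $B_r$ and $C_r$ with $r\ge6$, which contain $A_5$. The other such diagrams are not treated here.

\subsection{}
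For $k=2$, $Z$ is Leclerc's imaginary module \cite{Le}, and Williamson's counterexample has weight $2\beta$. Baumann \cite{Ba} studied canonical basis vectors of the corresponding weights in types $A_5$ and $D_4$.

The closest earlier results concern \emph{affine} diagrams. Kleshchev and Muth \cite{KM} found Schur algebras in the imaginary strata of affine quiver Hecke algebras, and Murata \cite{Mu} recently deformed their duality. In characteristic zero, Finkelberg and Fujita \cite{FF}, building on \cite{CW}, identified part of the dual canonical basis of type $A_1^{(1)}$ with perverse coherent sheaves, among which are the representations of $GL_k$. The idea of letting the symmetric group act on the powers of an imaginary module is taken from \cite{KM}. We also use the intertwiners and spectral parameters of Kang, Kashiwara and Kim \cite{KKK}, and a functorial form of Feigin's homomorphism \cite{Be}.

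A finite diagram has no imaginary roots to work with. Instead we select certain divided power words whose word spaces in $Z^{\circ n}$ all lie in one degree. This forces the quiver Hecke algebra to act on them through a subalgebra of $S(k,n)$. As $n$ varies these subalgebras define a subgroup scheme of $GL_k$, which we show is the whole group.

\subsection{}
Section \ref{S:QHA} collects facts about quiver Hecke algebras, and Section \ref{S:generic} describes induction at distinct spectral parameters. Section \ref{S:Schur} proves a general criterion for a Morita equivalence with the Schur algebra. The modules that satisfy it are constructed in Section \ref{S:constr}, and the applications are in Section \ref{S:appl}. Two calculations are deferred to Appendix \ref{S:app}.

\section{Quiver Hecke Algebras}\label{S:QHA}

\subsection{Root Data}
Let $\Gamma$ be an oriented simply-laced Dynkin diagram with nodes $I$, simple roots $\alpha_i$ and symmetric form $(\cdot,\cdot)$. For $\nu=\sum\nu_i\alpha_i$ of height $d$, let $I^\nu\subset I^d$ be the set of words of content $\nu$. Let $N$ be the maximal unipotent subgroup of the corresponding complex group, with simple root subgroups $x_i(t)$.

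\subsection{Generators and Basis Theorem}
Put $P_{ij}(u,v)=u-v$ if $i\to j$, and $P_{ij}=1$ otherwise. The symmetric group $S_d$, with generators $s_r$, acts on $\bigoplus_{\ui\in I^\nu}\F[y_1,\dots,y_d]e(\ui)$ by permuting variables and letters. We identify the quiver Hecke algebra $H(\nu)$ with its image in this faithful representation \cite{KL,Ro}. It is generated by the $e(\ui)$, the $y_r$, and
\[
\phi_re(\ui)=\begin{cases}(y_r-y_{r+1})^{-1}(s_r-1)e(\ui)&\text{if }i_r=i_{r+1},\\ s_rP_{i_ri_{r+1}}(y_r,y_{r+1})e(\ui)&\text{if }i_r\ne i_{r+1}.\end{cases}
\]
It is graded by $\deg y_r=2$ and $\deg\phi_re(\ui)=-(\alpha_{i_r},\alpha_{i_{r+1}})$. Choosing a reduced expression for each $w\in S_d$ gives a basis $\phi_wy_1^{a_1}\cdots y_d^{a_d}e(\ui)$. For $\zeta\in\F$, the substitution $y_r\mapsto y_r+\zeta$ is an automorphism fixing the $\phi_r$.

\subsection{Modules and Characters}\label{SS:modules}
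Modules are graded and finite dimensional unless they involve spectral parameters. The \emph{words} of $X$ are the $\ui$ with $e(\ui)X\ne0$. We write $X\circ Y$ for the induction product. We use the following facts from \cite[\S\S2.5--3.2]{KL}.
\begin{enumerate}
\item[(K1)] Irreducible modules are absolutely irreducible. Each has a unique self-dual shift, and its graded character is then invariant under $q\mapsto q^{-1}$.
\item[(K2)] A module $X$ has a class $[X]\in\C[N]$, for which the coefficient of $t_1\cdots t_d$ in $[X](x_{i_1}(t_1)\cdots x_{i_d}(t_d))$ is $\dim e(\ui)X$. The irreducible modules, up to shift, give a basis of $\C[N]$.
\item[(K3)] The graded character of $X\circ Y$ is the quantum shuffle product of the graded characters. In particular $[X\circ Y]=[X][Y]$.
\item[(K4)] Let $L$ be irreducible, and let $a$ be maximal such that a word of $L$ ends in $i^a$. The restriction of $L$ to $H(\nu-a\alpha_i)\otimes H(a\alpha_i)$ is $L'\boxtimes L(i^a)$, with both factors irreducible. The module $L$ is the head of $L'\circ L(i^a)$ and occurs in it once.
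\end{enumerate}
By (K2), no word of $X$ begins (or ends) with $i$ exactly when $[X]$ is left (or right) invariant under $x_i(t)$.

\begin{lem}\label{L:selfext}
If $L$ is irreducible, every exact sequence $0\to L\to X\to L\to0$ with maps of degree zero splits.
\end{lem}

\begin{proof}
We use induction on the height. Choose $i$ with $a>0$ in (K4). The algebra $H(a\alpha_i)$ is a matrix algebra over the ring $\Lambda$ of symmetric polynomials in $a$ variables. So the restriction of $X$ corresponds to a self-extension $X'$ of $L'$ over $H(\nu-a\alpha_i)\otimes\Lambda$. An element of $\Lambda$ of positive degree acts on $X'$ through an endomorphism of $L'$ of positive degree, hence by zero. By induction $X'$ splits. Frobenius reciprocity now gives a map $L'\circ L(i^a)\to X$ lifting the surjection onto $L$. Since $L$ occurs only once in the source, the image is a copy of $L$, and it splits the sequence.
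\end{proof}

\subsection{Divided Power Words}
Fix a word $\uc=(c_1,\dots,c_\ell)$. For $m\in\Z_{\ge0}^\ell$ let $\ui(m)=c_1^{m(1)}\cdots c_\ell^{m(\ell)}$, a word divided into $\ell$ \emph{blocks}. Put
\[
\Omega_m(X)=\{v\in e(\ui(m))X\mid \phi_rv=0\text{ whenever }r,r+1\text{ lie in one block}\}.
\]
The algebra of a block is a nil-Hecke algebra. Therefore $\Omega_m(X)=\epsilon_mX$ for a homogeneous idempotent $\epsilon_m$, and $\Omega_m$ is exact. We shift the grading of $\Omega_m(X)$ so that
\[
\dim_qe(\ui(m))X=\prod_a[m(a)]!\cdot\dim_q\Omega_m(X).
\]
With $t^m=\prod_at_a^{m(a)}$, (K2) gives
\begin{equation}\label{E:Feigin}
[X]\big(x_{c_1}(t_1)\cdots x_{c_\ell}(t_\ell)\big)=\sum_m\dim\Omega_m(X)\,t^m .
\end{equation}
Define a skew form by
\[
\la m,m'\ra=\sum_{a<b}(\alpha_{c_a},\alpha_{c_b})\big(m(a)m'(b)-m(b)m'(a)\big).
\]
If $X$ and $Y$ have weights $\nu$ and $\nu'$, then (K3) gives
\begin{equation}\label{E:shuffle}
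\dim_q\Omega_m(X\circ Y)=q^{-(\nu,\nu')/2}\sum_{m'+m''=m}q^{\la m',m''\ra/2}\dim_q\Omega_{m'}(X)\dim_q\Omega_{m''}(Y).
\end{equation}
Indeed, crossings between different blocks contribute the degree $-\sum_{a>b}m'(a)m''(b)(\alpha_{c_a},\alpha_{c_b})$. Shuffles within block $a$ contribute $q^{-m'(a)m''(a)}$ times a quantum binomial coefficient, which the factorials absorb.

\section{Induction at Distinct Parameters}\label{S:generic}

\subsection{Intertwiners}
Following \cite{KKK}, put $\theta_re(\ui)=((y_r-y_{r+1})\phi_r+1)e(\ui)$ if $i_r=i_{r+1}$, and $\theta_re(\ui)=\phi_re(\ui)$ otherwise. The product $\theta_w$ along a reduced expression of $w$ acts on polynomials as $w\pi_w$, where
\[
\pi_we(\ui)=\prod_{r<r',\ w(r)>w(r')}P_{i_ri_{r'}}(y_r,y_{r'})\,e(\ui).
\]

Let $\OO$ be a commutative $\F$-algebra and let $X_a$ be an $H(\nu_a)\otimes\OO$-module for $1\le a\le n$. Put $X=X_1\otimes_\OO\cdots\otimes_\OO X_n$ and $M=X_1\circ\cdots\circ X_n$. We call the factors \emph{separated} if $y_r-y_{r'}$ is invertible on $X$ whenever the positions $r,r'$ belong to different factors. In that case, for each shuffle $w$ of the factors, define
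\[
\widehat w:X\to M,\qquad \widehat wv=\theta_w\pi_w^{-1}v .
\]

\begin{lem}\label{L:generic}
For separated factors, each $\widehat w$ is injective and $M=\bigoplus_w\widehat wX$. Let $v\in e(\ui)X$, $r'=w^{-1}(r)$ and $r''=w^{-1}(r+1)$. Then $y_r\widehat wv=\widehat wy_{r'}v$, and
\[
\phi_r\widehat wv=\begin{cases}
\widehat w\,\phi_{r'}v&\text{if $r',r''$ belong to the same factor},\\
\widehat{s_rw}\,P_{i_{r'}i_{r''}}(y_{r'},y_{r''})v&\text{if they do not, and }i_{r'}\ne i_{r''},\\
(\widehat{s_rw}+\widehat w)(y_{r''}-y_{r'})^{-1}v&\text{if they do not, and }i_{r'}=i_{r''}.
\end{cases}
\]
\end{lem}

\begin{proof}
The element $\theta_w$ is $\phi_w$ times a product of differences between different factors, plus terms involving shorter permutations. So the first assertion follows from the basis theorem. After clearing denominators, the formulas become identities in $H(\sum\nu_a)$. They hold in the polynomial representation, where $\theta_w\pi_w^{-1}$ is the permutation $w$.
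\end{proof}

\subsection{Word Spaces of a Separated Product}

\begin{prp}\label{P:J}
For separated factors there is an isomorphism
\[
J:\bigoplus_{m^1+\cdots+m^n=m}\Omega_{m^1}(X_1)\otimes\cdots\otimes\Omega_{m^n}(X_n)\longrightarrow\Omega_m(M),\qquad J(v)=\sum_w\widehat wv,
\]
where $w$ runs over the shuffles that place $m^a(b)$ letters of the $a$th factor in block $b$. It has the following properties.
\begin{enumerate}
\item[(i)] $J$ may be computed in stages, by first multiplying together consecutive factors.
\item[(ii)] Interchanging two adjacent factors gives an isomorphic module, and under $J$ the isomorphism is the flip. For graded modules it is homogeneous.
\item[(iii)] Let $\OO=\F$ and let the $X_a$ be finite dimensional. If $x$ lies in $\epsilon_mH(\sum\nu_a)\epsilon_{\tilde m}$, then each matrix block of $J^{-1}xJ$ is a sum of tensor products of operators from the spaces $\epsilon_{m^a}H(\nu_a)\epsilon_{\tilde m^a}$.
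\end{enumerate}
\end{prp}

\begin{proof}
Write a vector of $e(\ui(m))M$ as $\sum\widehat wv_w$, and let $r,r+1$ lie in one block. By Lemma \ref{L:generic}, the vector is killed by $\phi_r$ exactly when two conditions hold for all $w$. If $r',r''$ belong to the same factor, then $\phi_{r'}v_w=0$. If they do not, then $v_w=v_{s_rw}$. So $v_w$ depends only on $(m^1,\dots,m^n)$ and lies in $\bigotimes\Omega_{m^a}(X_a)$. This proves that $J$ is bijective.

Part (i) holds because $\theta_{ww'}=\theta_w\theta_{w'}$ when lengths add. A shuffle is a labelling of the positions by the factors, and in these terms the formulas of Lemma \ref{L:generic} do not mention the order of the factors. This gives the isomorphism in (ii). It is induced by $v_1\otimes v_2\mapsto\widehat w(v_2\otimes v_1)$ for the longest shuffle $w$, whose degree depends only on the two weights.

In (iii), the inverses of the differences are polynomials in the $y_r$. So by Lemma \ref{L:generic} every matrix block of $x$ on $\bigoplus\widehat wX$ lies in the image of $\bigotimes H(\nu_a)$. Finally, $J^{-1}$ is computed by projecting to one shuffle for each $(m^1,\dots,m^n)$.
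\end{proof}

\section{Tensor Powers and Schur Algebras}\label{S:Schur}

\subsection{A Criterion}\label{SS:criterion}
Fix an irreducible $H(\beta)$-module $Z$, a word $\uc$, a linear form $\omega$ on $\Z^\ell$ and an integer $\omega_0$. In this section $\beta$ is arbitrary. For an $H(n\beta)$-module $X$ put
\[
\Phi(X)=\bigoplus_{\omega(m)=n\omega_0}\Omega_m(X),\qquad \chi(X)=\sum_{\omega(m)=n\omega_0}\dim\Omega_m(X)\,t^m .
\]
We assume the following.
\begin{enumerate}
\item[(H1)] $\Omega_m(Z)=0$ if $\omega(m)<\omega_0$. Moreover $\chi(Z)=t^{m_1}+\cdots+t^{m_k}$, where the $m_j$ are linearly independent and $\la m_j,m_l\ra=0$ for all $j,l$.
\item[(H2)] For each $n$, as $L$ runs over the distinct composition factors of $Z^{\circ n}$, the $\chi(L)$ are linearly independent symmetric polynomials in $t^{m_1},\dots,t^{m_k}$.
\end{enumerate}
Put $V=\Phi(Z)$ and choose a basis $v_j\in\Omega_{m_j}(Z)$. The Schur algebra is $S(k,n)=\End_{S_n}(V^{\otimes n})$. Its modules are the polynomial representations of $GL_k$ of degree $n$ \cite{Gr}.

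\begin{thm}\label{T:criterion}
Under (H1) and (H2), the functor $\Phi$ is an equivalence from modules over $H(n\beta)/\Ann Z^{\circ n}$ to $S(k,n)$-modules. It sends $Z^{\circ n}$ to $V^{\otimes n}$, and $\chi(X)$ is the formal character of $\Phi(X)$ in the variables $t^{m_j}$.
\end{thm}

Put $W_n=\Phi(Z^{\circ n})$. By (K1), $V$ lies in a single degree. By (H1) and \eqref{E:shuffle}, $\chi(Z^{\circ n})=\chi(Z)^n$, and \emph{$W_n$ lies in a single degree}.

Let $\A_n\subset\End_\F(W_n)$ be the image of the algebra $\bigoplus\epsilon_mH(n\beta)\epsilon_{m'}$, summed over $\omega(m)=\omega(m')=n\omega_0$. Only the elements of degree zero act nontrivially. By (H2), $\Phi$ kills no composition factor of $Z^{\circ n}$. Hence $\Phi$ is represented by a projective generator for $H(n\beta)/\Ann Z^{\circ n}$, and is a Morita equivalence with $\A_n$. It remains to prove that $\A_n=S(k,n)$.

\subsection{A Constant Basis}
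Let $Z[\zeta]=Z\otimes\F[\zeta]$, where $y_r$ acts by $y_r+\zeta$ and $\deg\zeta=2$. Put
\[
M_n=Z[\zeta_1]\circ\cdots\circ Z[\zeta_n].
\]
Then $\Phi(M_n)$ is a graded free $\F[\zeta_1,\dots,\zeta_n]$-module, and its fibre at $0$ is $W_n$. Since $W_n$ lies in one degree, we may identify it with the lowest degree part, so that
\[
\Phi(M_n)=W_n\otimes\F[\zeta_1,\dots,\zeta_n].
\]
An element of degree zero acts by $a\otimes1$ with $a\in\A_n$, and every $a\in\A_n$ arises in this way. In particular \emph{the action of $\A_n$ is the same on every fibre}.

After inverting the $\zeta_a-\zeta_b$, the factors of $M_n$ are separated. By (H1) and Proposition \ref{P:J}, $\Phi(M_n)$ then has the homogeneous basis
\[
v_\sigma=J(v_{\sigma_1}\otimes\cdots\otimes v_{\sigma_n}),\qquad\sigma\in\{1,\dots,k\}^n .
\]

\begin{lem}\label{L:constant}
There are integers $\kappa(j,l)$, independent of $n$, such that the vectors
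\[
u_\sigma=\prod_{a<b}(\zeta_a-\zeta_b)^{-\kappa(\sigma_a,\sigma_b)}\,v_\sigma
\]
form a basis of $W_n$.
\end{lem}

\begin{proof}
Let $n=2$. The module $M_2$ is obtained from $Z[\zeta_1-\zeta_2]\circ Z$ by extending scalars and adding $\zeta_2$ to every $y_r$. This does not change $J$. So $v_{jl}$ is a homogeneous element of $W_2\otimes\F[(\zeta_1-\zeta_2)^{\pm1}]$. Hence it is a power of $\zeta_1-\zeta_2$ times a vector of $W_2$. This defines $\kappa$ and proves the case $n=2$.

For general $n$, let $\OO$ be the localization of $\F[\zeta_1,\dots,\zeta_n]$ at a prime of height one. We claim that the $u_\sigma$ form an $\OO$-basis of $W_n\otimes\OO$. If every $\zeta_a-\zeta_b$ is a unit, this is Proposition \ref{P:J}. Otherwise the prime is generated by one difference $\zeta_a-\zeta_b$, and the others are units. By Proposition \ref{P:J}(ii) we may assume $b=a+1$. Treat $Z[\zeta_a]\circ Z[\zeta_{a+1}]$ as a single factor. It is separated from the rest over $\OO$, so the claim follows from Proposition \ref{P:J}(i) and the case $n=2$.

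Therefore the matrix expressing the $u_\sigma$ in a basis of $W_n$ has polynomial entries and nonzero constant determinant. Its columns are homogeneous, so they all have degree zero.
\end{proof}

\subsection{The Symmetric Group}

\begin{prp}\label{P:bialg}
There are identifications $W_n=V^{\otimes n}$ under which
\begin{enumerate}
\item[(a)] $\A_n$ contains the projections onto the weight spaces of the diagonal torus $T\subset GL_k$;
\item[(b)] $\A_n\subset S(k,n)$;
\item[(c)] $\A_{n+1}\subset\A_n\otimes\End(V)$.
\end{enumerate}
\end{prp}

\begin{proof}
First identify $u_\sigma$ with $v_{\sigma_1}\otimes\cdots\otimes v_{\sigma_n}$. The $m_j$ are linearly independent, so the weight spaces are the $\Omega_m(Z^{\circ n})$. This gives (a).

For (c), regard $M_{n+1}$ as $M_n\circ Z[\zeta_{n+1}]$. By Proposition \ref{P:J}(i), the map $J$ for these two factors satisfies
\[
J(u_\sigma\otimes v_l)=\prod_{a\le n}(\zeta_a-\zeta_{n+1})^{\kappa(\sigma_a,l)}\,u_{\sigma l}.
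\]
Specialize to $\zeta_1=\cdots=\zeta_n=1$ and $\zeta_{n+1}=0$. The two factors remain separated, and $J(u_\sigma\otimes v_l)=u_{\sigma l}$. The first factor becomes $Z^{\circ n}$ twisted by an automorphism, so $H(n\beta)$ has the same image in its endomorphisms. Now (c) follows from Proposition \ref{P:J}(iii).

For (b), interchange the factors $a$ and $a+1$ of $M_n$, over the field of fractions. Write $(j,l)=(\sigma_a,\sigma_{a+1})$. By Proposition \ref{P:J}(ii) we obtain an operator $\rho_a$ that commutes with $\A_n$ and satisfies
\[
\rho_au_\sigma=(-1)^{\kappa(l,j)}(\zeta_a-\zeta_{a+1})^{\kappa(l,j)-\kappa(j,l)}\,u_{s_a\sigma}.
\]
It is homogeneous, so the exponent does not depend on $(j,l)$. Taking $j=l$ shows that the exponent is zero. Thus $\rho_a$ is the flip up to the symmetric signs $(-1)^{\kappa(j,l)}$.

These signs can be removed. In characteristic $2$ there is nothing to do. Otherwise the two eigenspaces of $\rho_1$ on $W_2$ are $\A_2$-modules, so by (H2) they have symmetric characters. Hence all the $u_{jj}$ lie in the same eigenspace, and $c=(-1)^{\kappa(j,j)}$ does not depend on $j$. Multiply each $u_\sigma$ by
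\[
\prod_{a<b,\ \sigma_a>\sigma_b}c\,(-1)^{\kappa(\sigma_a,\sigma_b)} .
\]
In the new basis $c\rho_a$ is the flip, which proves (b). The identification $W_{n+1}=W_n\otimes V$ has changed by a sign that depends only on the weights of the two tensor factors. By (a) this change lies in $\A_n\otimes\End(V)$, so (c) is preserved.
\end{proof}

\subsection{Proof of Theorem \ref{T:criterion}}
By (K1) we may assume that $\F$ is algebraically closed. The dual of $S(k,n)$ is the degree $n$ part of the bialgebra $\F[\mathrm{Mat}_k]$. Let $\mathcal I_n$ be the annihilator of $\A_n$ in it, and let $\mathcal I=\bigoplus_n\mathcal I_n$. Each $\A_n$ is a subalgebra, so $\mathcal I$ is a coideal. By Proposition \ref{P:bialg}(c), it is also an ideal. Put $B=\F[\mathrm{Mat}_k]/\mathcal I$, so that $B_n$-comodules are $\A_n$-modules, and put
\[
G=\operatorname{Spec}B[\det{}^{-1}].
\]
This is a closed submonoid scheme of $GL_k$. It contains $T$ by Proposition \ref{P:bialg}(a). It is a subgroup scheme: for a Noetherian $\F$-algebra $\OO$ and $g\in G(\OO)$, the decreasing chain of closed subschemes $g^aG_\OO$ stabilizes, so $gG_\OO=G_\OO$. It suffices to prove that $G=GL_k$, since this forces $\mathcal I=0$.

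\emph{Step 1: passing from $G$ to $\A_n$.} Let $\overline B$ be the image of $B$ in $\F[G]$. A fixed power of $\det$ kills the kernel of $B\to\overline B$, and multiplication by this power is a coalgebra map $\overline B\to B$. Let $U$ be a finite dimensional $G$-module on which the scalar matrices act by a character. For large $r$ the coefficients of $U\otimes\det^r$ lie in $\overline B$. So, increasing $r$, the module $U\otimes\det^r$ comes from an $\A_n$-module with the same submodules. By (H2) and Lemma \ref{L:selfext}, we conclude:
\begin{enumerate}
\item the irreducible $G$-modules have symmetric, linearly independent $T$-characters;
\item the trivial $G$-module has no nonsplit self-extension.
\end{enumerate}
For (2) we use that $\A_n$ lies in degree zero, so an extension of $\A_n$-modules corresponds to an extension of $H(n\beta)$-modules with maps of degree zero.

\emph{Step 2: $G$ is connected.} The torus acts trivially on every representation of the finite group $\pi_0(G)$. By (1), the only irreducible representation of $\pi_0(G)$ is the trivial one. So $\pi_0(G)$ is trivial in characteristic zero and is a $p$-group in characteristic $p$. By (2) it has no quotient of order $p$. Hence it is trivial.

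\emph{Step 3: $G=GL_k$.} The smooth connected group $G_{\mathrm{red}}$ contains $T$, so it is generated by $T$ and the root subgroups $U_{jl}$ that it contains. Taking commutators shows that the relation $U_{jl}\subset G_{\mathrm{red}}$ is transitive on distinct indices. So if $G_{\mathrm{red}}\ne GL_k$, it stabilizes a proper nonzero coordinate subspace of $V$.

In characteristic zero $G=G_{\mathrm{red}}$, and this contradicts the symmetry in (1). In characteristic $p$, if a matrix entry vanishes on $G_{\mathrm{red}}$, then its $p^r$th power vanishes on $G$ for large $r$. So the same coordinate subspace is a $G$-submodule of the $r$th Frobenius twist of $V$. This again contradicts (1). \qed

\section{Construction of the Representations}\label{S:constr}

\subsection{Type $A_{3k-1}$}\label{SS:A}
Let $I=\{1,\dots,3k-1\}$ and $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$. The weight of the introduction is
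\[
\beta=(\varepsilon_1+\cdots+\varepsilon_k)-(\varepsilon_{2k+1}+\cdots+\varepsilon_{3k}).
\]
Let $\CC_n$ be the category of $H(n\beta)$-modules all of whose words begin and end with a letter in $\{k,2k\}$. It is closed under subquotients, and $\CC_n\circ\CC_{n'}\subset\CC_{n+n'}$.

Write a unitriangular matrix $g\in N$ in $k\times k$ blocks $g_{ab}$, $1\le a,b\le3$. Define $z_0,\dots,z_k\in\C[N]$ by
\begin{equation}\label{E:z}
R=g_{13},\qquad R'=g_{12}g_{22}^{-1}g_{23}-g_{13},\qquad \det(R+\tau R')=\sum_{j=0}^kz_j\tau^j .
\end{equation}
Let $N_0\subset N$ be the block diagonal subgroup and $N'\subset N$ the subgroup with identity diagonal blocks. The $z_j$ have weight $\beta$ and are bi-invariant under $N_0$.

\begin{lem}\label{L:invariants}
If $X\in\CC_n$, then $[X]$ is a homogeneous polynomial of degree $n$ in $z_0,\dots,z_k$.
\end{lem}

\begin{proof}
The function $[X]$ is bi-invariant under $N_0$, so it is determined by its restriction to $N'$. That restriction is a highest weight vector for conjugation by $GL_k^3$. Its weight is trivial on $SL_k^3$, so it is a semi-invariant, with trivial character on the middle factor.

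A generic element of $N'$ is conjugate to one with $g_{23}=1$. On this locus $(R,R')$ is an arbitrary pair of matrices, and $[X]$ is a semi-invariant of the pair under left and right multiplication. Such a function is determined by its values on pairs of diagonal matrices. There it is homogeneous of degree $n$ in each pair $(R_{jj},R'_{jj})$ and symmetric in $j$. By the fundamental theorem on symmetric polynomials, it is a form of degree $n$ in the coefficients of $\prod_j(R_{jj}+\tau R'_{jj})$.
\end{proof}

For $1\le j\le k$ consider the hook word
\[
h_j=(k,\,k+1,\dots,k+j-1,\,k-1,k-2,\dots,k-j+1),
\]
and let $\bar h_j$ be its reverse. Let $h'$ be obtained from $h_k\cdots h_1$ by adding $k$ to every letter. We take
\[
\uc=h_k\cdots h_1\cdot h'\cdot\bar h_1\cdots\bar h_k .
\]
Let $a_j,b,\bar a_j\in\Z^\ell$ be the indicator vectors of the segments $h_j,h',\bar h_j$. Give $\omega$ the value $2j-2$ at the letter $k$ of $h_j$ and of $\bar h_j$, the value $-1$ at their other letters, and the value $1$ at each letter of $h'$. Put $\omega_0=k^2$. For $S\subset\{1,\dots,k\}$ put
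\[
m_S=\sum_{j\notin S}a_j+b+\sum_{j\in S}\bar a_j,\qquad \xi_j=t^{\bar a_j-a_j}.
\]
The next two lemmas are proved in Appendix \ref{S:app}.

\begin{lem}\label{L:initial}
At $g=x_{c_1}(t_1)\cdots x_{c_\ell}(t_\ell)$ we have $\det g_{23}=t^b$, and
\[
\det(R+\tau R')=t^{m_\emptyset}\prod_{j=1}^k(1+\tau\xi_j)+(\text{multiples of monomials $t^m$ with }\omega(m)>\omega_0).
\]
\end{lem}

\begin{lem}\label{L:form}
We have $\la m_S,m_{S'}\ra=0$ and $\la m_S,b\ra=2|S|-k$ for all $S,S'$.
\end{lem}

Let $e_j$ denote the $j$th elementary symmetric polynomial in $\xi_1,\dots,\xi_k$. For $X\in\CC_n$, Lemmas \ref{L:invariants} and \ref{L:initial} and equation \eqref{E:Feigin} show that $\Omega_m(X)=0$ if $\omega(m)<n\omega_0$, and that
\begin{equation}\label{E:subst}
\chi(X)\text{ is obtained from }[X]\text{ by the substitution }z_j\mapsto t^{m_\emptyset}e_j .
\end{equation}
The elements $t^{m_\emptyset}e_j$, $0\le j\le k$, are algebraically independent. So $\chi(X)$ determines $[X]$, and $\Phi$ kills no nonzero object of $\CC_n$.

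\begin{prp}\label{P:Zj}
For $0\le j\le k$ there is an irreducible module $Z_j\in\CC_1$ with $[Z_j]=z_j$.
\end{prp}

\begin{proof}
Let $Y$ and $Y'$ be the homogeneous modules \cite{KR1} attached to the $k\times k$ squares whose diagonals have content $k$ and $2k$ respectively. Their words are the content sequences of standard tableaux, each occurring once. These are also the words of the minors $\det g_{12}$ and $\det g_{23}$, as one sees in the $k$th exterior power of the natural representation. So $Y\circ Y'\in\CC_1$, and
\[
[Y\circ Y']=\det g_{12}\det g_{23}=\det(R+R')=z_0+\cdots+z_k .
\]
Thus $\chi(Y\circ Y')=\sum_St^{m_S}$. By Lemma \ref{L:initial}, the only nonzero $\Omega_m(Y')$ has $m=b$. By \eqref{E:shuffle}, (K1) and Lemma \ref{L:form}, the line $\Omega_{m_S}(Y\circ Y')$ therefore lies in degree $|S|$ plus a constant.

Let $L$ be a composition factor of $Y\circ Y'$. By \eqref{E:subst}, $[L]$ is a sum of distinct $z_j$. The nonzero summands of $\Phi(L)$ are lines, so by (K1) they all lie in the same degree. Hence only one $z_j$ occurs in $[L]$.
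\end{proof}

\begin{thm}\label{T:typeA}
Let $Z=Z_1$. Over every field and for every $n$, the functor $\Phi$ is a Morita equivalence between $H(n\beta)/\Ann Z^{\circ n}$ and $S(k,n)$, sending $Z^{\circ n}$ to $V^{\otimes n}$.
\end{thm}

\begin{proof}
Take $m_j=m_{\{j\}}$. Then (H1) follows from Lemmas \ref{L:initial} and \ref{L:form}, and (H2) follows from (K2) and \eqref{E:subst}. Apply Theorem \ref{T:criterion}.
\end{proof}

\subsection{The Irreducible Modules in $\CC_n$}
Let $f$ be a symmetric polynomial in $\xi_1,\dots,\xi_k$ of degree at most $n$ in each variable. Write $f=F(e_1,\dots,e_k)$, so that $\deg F\le n$, and put
\[
f^{[n]}=z_0^n\,F(z_1/z_0,\dots,z_k/z_0)\in\C[N].
\]
For a partition $\lambda$ with at most $k$ rows, let $\Delta(\lambda)$ and $L(\lambda)$ be the Weyl module and the irreducible module of $GL_k(\overline\F)$ with highest weight $\lambda$.

\begin{thm}\label{T:simples}
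The self-dual irreducible modules in $\CC_n$ are modules $L_n(\lambda)$ indexed by the partitions $\lambda$ with at most $k$ rows and $\lambda_1\le n$. They satisfy
\[
[L_n(\lambda)]=(\ch L(\lambda))^{[n]},
\]
and $\Phi(L_n(\lambda))$ lies in degree zero.
\end{thm}

\begin{proof}
By Lemma \ref{L:invariants} and Proposition \ref{P:Zj}, the classes of the products $Z_{j_1}\circ\cdots\circ Z_{j_n}$ span the same space as the irreducible classes in $\CC_n$. This is the space of all $f^{[n]}$. So every irreducible $X\in\CC_n$ occurs in such a product. By \eqref{E:shuffle} and Lemma \ref{L:form}, $\Phi(X)$ lies in a single degree, which is zero if $X$ is self-dual. Also $[X]=f^{[n]}$ with $f$ homogeneous, say of degree $d$.

We claim that $X\circ Z_0$ is irreducible. The module $Z_0\circ Z_0$ is irreducible because its image under $\Phi$ is a line. We use the following result of \cite[\S3.2]{KKKO}. For irreducible $X$ and $Z_0$ with $Z_0\circ Z_0$ irreducible, the renormalized $R$-matrices $X\circ Z_0\to Z_0\circ X$ and $Z_0\circ X\to X\circ Z_0$ are nonzero homogeneous maps, and $X\circ Z_0$ is irreducible if their degrees add up to zero. By \eqref{E:shuffle}, both products have $\Phi$ concentrated in the same degree. Since $\Phi$ is faithful, both maps have degree zero. This proves the claim.

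For each partition $\lambda$ of $d$ with at most $k$ rows, Theorem \ref{T:typeA} gives an irreducible module of class $(\ch L(\lambda))^{[d]}$. Let $n'=\max(n,d)$. By the claim, the $(\ch L(\lambda))^{[n']}$ are irreducible classes, and so is $f^{[n']}$. The $\ch L(\lambda)$ span the symmetric polynomials of degree $d$, so (K2) forces $f=\ch L(\lambda)$ for some $\lambda$. Necessarily $\lambda_1\le n$. Every such $\lambda$ occurs, by counting dimensions.
\end{proof}

\subsection{Type $D_4$}
Label the central node $0$ and the others $1,2,3$. Let $\beta=2\alpha_0+\alpha_1+\alpha_2+\alpha_3$ be the highest root. Let $Z$ be the six-dimensional homogeneous module \cite{KR1} whose words are $(0,i,i',i'',0)$ with $\{i,i',i''\}=\{1,2,3\}$.

\begin{thm}\label{T:typeD}
Over every field, $H(n\beta)/\Ann Z^{\circ n}$ is Morita equivalent to $S(2,n)$, and $Z^{\circ n}$ corresponds to $V^{\otimes n}$.
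\end{thm}

\begin{proof}
Take $\uc=(0,1,2,3,0,1,2,3,0)$, $\omega(m)=-m(5)$ and $\omega_0=-1$. The words of $Z$ show that $\Omega_m(Z)=0$ for $m(5)>1$, and that $\chi(Z)=t^{m_1}+t^{m_2}$ with
\[
m_1=(1,1,1,1,1,0,0,0,0),\qquad m_2=(0,0,0,0,1,1,1,1,1).
\]
Put $\gamma=\beta-\alpha_0$. Then $\la m_1,m_2\ra=(\gamma,\alpha_0)+(\gamma,\gamma)+(\alpha_0,\gamma)=0$. This is (H1).

The words of $Z^{\circ n}$ begin and end with $0$. As in Lemma \ref{L:invariants}, the class of a composition factor is therefore an $SL_2^3$-invariant function of weight $n\beta$ on the nilradical
\[
(\C^2\otimes\C^2\otimes\C^2)\oplus\C
\]
of the maximal parabolic subalgebra attached to the node $0$. The invariants of $2\times2\times2$ tensors are the polynomials in Cayley's hyperdeterminant, which has weight $2\beta$. So these functions form a space of dimension $\lfloor n/2\rfloor+1$.

Let $f(g)$ be the matrix coefficient of $g$ in the adjoint representation from the lowest root vector to the highest. It has weight $2\beta$ and is bi-invariant under $x_1,x_2,x_3$. Root strings have at most three elements, and the only path along $\uc$ from $-\beta$ to $\beta$ passes through $-\gamma,-\alpha_0,\alpha_0,\gamma$. Hence
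\[
f(x_{c_1}(t_1)\cdots x_{c_9}(t_9))=\pm t^{m_1+m_2}.
\]
The products $[Z]^af^b$ with $a+2b=n$ thus have linearly independent symmetric terms of lowest $\omega$-weight. By the dimension count they form a basis of the space above. This gives (H2), and Theorem \ref{T:criterion} applies.
\end{proof}

\section{Applications}\label{S:appl}

\subsection{Decomposition Numbers}\label{SS:decomp}

\begin{cor}\label{C:decomp}
In type $A_{3k-1}$, reduce the module $L_n(\lambda)$ from $\Q$ to $\F_p$. The graded multiplicity of $L_n(\mu)$ in the reduction is the integer $[\Delta(\lambda):L(\mu)]$, and there are no other composition factors.
\end{cor}

\begin{proof}
Reduction preserves graded characters. So the reduction lies in $\CC_n$, has class $(\ch\Delta(\lambda))^{[n]}$, and has $\Phi$ in degree zero. Apply Theorem \ref{T:simples}.
\end{proof}

The decomposition matrix of a symmetric group is a submatrix of that of a Schur algebra \cite[\S6.6]{Gr}. So all decomposition numbers of symmetric groups occur for quiver Hecke algebras of finite type $A$, in modules chosen independently of $p$.

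\begin{cor}
Let $\Gamma$ be a connected simply-laced Dynkin diagram and $p$ a prime. The irreducible characters of the quiver Hecke algebras of $\Gamma$ are the same in characteristics $0$ and $p$ if and only if $\Gamma=A_r$ with $r\le4$.
\end{cor}

\begin{proof}
For $r\le4$ the cluster monomials form a basis of $\C[N]$, and the assertion is contained in \cite{Mc}. Any other $\Gamma$ contains $A_5$ or $D_4$. The Weyl module $\Delta((p))$ of $GL_2$ is reducible in characteristic $p$. By Theorem \ref{T:typeA} or \ref{T:typeD}, the corresponding composition factor of $Z^{\circ p}$ therefore has a strictly smaller character in characteristic $p$.
\end{proof}

\subsection{The Dual Canonical Basis}\label{SS:canonical}
In characteristic zero the irreducible classes form the dual canonical basis, specialized at $q=1$ \cite{VV}. Let $\lambda'$ be the transpose of $\lambda$, and put $z_j=0$ unless $0\le j\le k$. Theorem \ref{T:simples} and the dual Jacobi--Trudi formula give the following.

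\begin{cor}
For every $\lambda$ with at most $k$ rows and $\lambda_1\le n$, the function
\[
b_n(\lambda)=\det\big(z_{\lambda'_a-a+b}\big)_{1\le a,b\le n}
\]
belongs to the dual canonical basis of type $A_{3k-1}$. These functions multiply by the Littlewood--Richardson rule for $GL_k$:
\[
b_n(\lambda)\,b_{n'}(\mu)=\sum_\nu c_{\lambda\mu}^\nu\,b_{n+n'}(\nu).
\]
\end{cor}

\subsection{Prime Modules}\label{SS:prime}
An irreducible module is \emph{prime} if it is not a product of two modules of nonzero weight. In this subsection $\F=\C$, and $\Ext^1$ is taken among ungraded modules.

\begin{thm}\label{T:prime}
Let $\lambda\ne0$ have fewer than $k$ rows, and let $n=\lambda_1$. Then $L=L_n(\lambda)$ is prime, and $\dim\Ext^1(L,L)$ is at least the number of distinct column lengths of $\lambda$.
\end{thm}

\begin{proof}
Suppose that $L\cong X\circ X'$. Then $X$ and $X'$ are irreducible, and their words begin and end in $\{k,2k\}$. As in Lemma \ref{L:invariants}, $[X]$ and $[X']$ are highest weight vectors for $GL_k^3$. Their $SL_k^3$-weights add up to zero, so both are semi-invariants.

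Consider the points of $N'$ with diagonal blocks $g_{12},g_{13},g_{23}$, where $g_{12}$ and $g_{23}$ have first entry zero. These points are fixed by $\mathrm{diag}(t,1,\dots,1)$ in the middle factor $GL_k$. If that factor had a nontrivial character on $[X]$, then $[X]$ would vanish at all of them. But there $[L]=(\det R)^ns_\lambda(-1,\xi_2,\dots,\xi_k)$, where $s_\lambda$ is the Schur polynomial and the $\xi_j=R'_{jj}/R_{jj}$, $j\ge2$, are arbitrary. This is not identically zero, since $s_\lambda$ is homogeneous. So the character is trivial, and $X\in\CC_a$, $X'\in\CC_{n-a}$ for some $a$.

By Theorem \ref{T:simples}, $L(\lambda)$ is then a tensor product $L(\mu)\otimes L(\mu')$ with $\mu_1\le a$ and $\mu'_1\le n-a$. In characteristic zero one factor, say $L(\mu)$, must be a power of the determinant. Since $\lambda_k=0$, we get $\mu=0$ and $\mu'=\lambda$. Hence $a=0$, and $L$ is prime.

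Now let $Y=Z_{\lambda'_1}\circ\cdots\circ Z_{\lambda'_n}$, shifted so that $\Phi(Y)$ lies in degree zero. All its composition factors are self-dual. By \cite{VV}, $H(n\beta)$ is graded Morita equivalent to a non-negatively graded algebra with semisimple degree zero part, whose irreducible modules in degree zero correspond to the self-dual ones. So $Y$ is semisimple, and $L$ is a direct summand of it.

Put $m=\sum_am_{\{1,\dots,\lambda'_a\}}$. Then $\Omega_m(Y)=\Omega_m(L)$ is a line. Let $\eta_j$ be the sum of the $y_r$ over the block of $\ui(m)$ that comes from the letter $k$ of $\bar h_j$. It preserves $\Omega_m$, and it acts by zero on $\Omega_m(L)$ for degree reasons. On a self-extension of $L$ it therefore maps the quotient line to the subline by a scalar. This scalar is a linear form on $\Ext^1(L,L)$.

Deform $Y$ to $Z_{\lambda'_1}[\zeta_1]\circ\cdots\circ Z_{\lambda'_n}[\zeta_n]$. By Lemma \ref{L:generic} and Proposition \ref{P:J}, $\eta_j$ acts on $\Omega_m$ of this module by $\sum_{a:\,\lambda'_a\ge j}\zeta_a$. The first order deformation in the direction $\zeta_a$ is a self-extension of $Y$. Project its class to $\Ext^1(L,L)$. The form attached to $\eta_j$ takes the value $1$ on this class if $j\le\lambda'_a$, and the value $0$ otherwise. So the classes belonging to distinct column lengths are linearly independent.
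\end{proof}

Chari, Moura and Young conjectured that an irreducible finite dimensional module over a quantum affine algebra is prime if and only if its space of self-extensions is one-dimensional \cite{CMY}.

\begin{cor}
For generic $q$, the algebra $U_q(\widehat{\mathfrak{sl}}_{3k})$ has a prime irreducible finite dimensional module $M$ with $\dim\Ext^1(M,M)\ge k-1$ for every $k\ge2$. In particular the conjecture of \cite{CMY} is false for $U_q(\widehat{\mathfrak{sl}}_9)$.
\end{cor}

\begin{proof}
By \cite{Fu}, there is a monoidal equivalence from the finite dimensional quiver Hecke modules of type $A_{3k-1}$ on which the $y_r$ are nilpotent to the Hernandez--Leclerc category $\CC_Q$ for $U_q(\widehat{\mathfrak{sl}}_{3k})$. This category is a Serre subcategory, defined by restricting the variables that may occur in highest monomials. Highest monomials multiply, so the tensor factors of an irreducible object of $\CC_Q$ lie in $\CC_Q$. The equivalence therefore preserves primality and $\Ext^1$. Apply Theorem \ref{T:prime} to $\lambda=(k-1,k-2,\dots,1)$.
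\end{proof}

\appendix
\section{Calculations}\label{S:app}

\subsection{Proof of Lemma \ref{L:initial}}
Write $g=\mathsf a\mathsf b\mathsf c$, according to the three parts $h_k\cdots h_1$, $h'$ and $\bar h_1\cdots\bar h_k$ of $\uc$. The matrices $\mathsf a$ and $\mathsf c$ involve only the blocks $1,2$, and $\mathsf b$ involves only the blocks $2,3$. Multiplying out gives
\[
g_{13}=\mathsf a_{12}\mathsf b_{23},\quad g_{23}=\mathsf a_{22}\mathsf b_{23},\quad g_{22}=\mathsf a_{22}\mathsf b_{22}\mathsf c_{22},\quad g_{12}=\mathsf a_{11}\mathsf c_{12}+\mathsf a_{12}\mathsf b_{22}\mathsf c_{22}.
\]
The diagonal blocks have determinant $1$. Hence $\det g_{23}=\det\mathsf b_{23}$, and
\begin{equation}\label{E:pencil}
\det(R+\tau R')=\det\mathsf b_{23}\cdot\det\big(\mathsf a_{11}^{-1}\mathsf a_{12}\mathsf b_{22}+\tau\,\mathsf c_{12}\mathsf c_{22}^{-1}\big).
\end{equation}
The minor $\det\mathsf b_{23}$ has total degree $k^2$, and degree at most one in each of the $k^2$ variables of $h'$. So it is a multiple of $t^b$. The multiple is $1$, since $h'$ is the content sequence of a standard tableau of the square.

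Put $D(\mathsf a)=\mathsf a_{11}^{-1}\mathsf a_{12}$. Index its rows by $j'$, meaning row $k+1-j'$ of $g$, and its columns by $j''$, meaning column $k+j''$ of $g$. We have the rule
\[
D(\mathsf a\mathsf a')=D(\mathsf a')+(\mathsf a'_{11})^{-1}D(\mathsf a)\,\mathsf a'_{22}.
\]
So $D(\mathsf a)$ is a sum of $k$ terms, one for the letter $k$ in each $h_j$. The $j$th term is $t\,(\mathsf a'_{11})^{-1}E\,\mathsf a'_{22}$. Here $t$ is the variable of that letter, $E$ is the matrix unit at $j'=j''=1$, and $\mathsf a'$ is the product over all later letters of $h_k\cdots h_1$.

These later letters lie between $k-j+1$ and $k+j-1$. So the $j$th term is supported in $j',j''\le j$. Each monomial of its $(j',j'')$ entry contains $t$ and $j'+j''-2$ other variables. Its $\omega$-weight is therefore $2j-j'-j''$, which is positive unless $j'=j''=j$.

The factors coming from $h_{j-1},\dots,h_1$ do not affect row $j'=j$ or column $j''=j$. So the $(j,j)$ entry of the $j$th term is computed from $h_j$ alone, and equals $(-1)^{j-1}t^{a_j}$. Thus, modulo terms of positive weight,
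\[
D(\mathsf a)\equiv\mathrm{diag}\big((-1)^{j-1}t^{a_j}\big).
\]

The matrix $\mathsf c^{-1}$ is a product along $h_k\cdots h_1$ with negated variables, and $\mathsf c_{12}\mathsf c_{22}^{-1}=-D(\mathsf c^{-1})$. Since $h_j$ has odd length,
\[
\mathsf c_{12}\mathsf c_{22}^{-1}\equiv\mathrm{diag}\big((-1)^{j-1}t^{\bar a_j}\big).
\]
Also $\mathsf b_{22}\equiv1$. The sign $\prod_j(-1)^{j-1}$ cancels the sign that comes from reversing the order of the rows. So \eqref{E:pencil} equals $t^b\prod_j(t^{a_j}+\tau t^{\bar a_j})$ plus terms of weight greater than $k^2$. \qed

\subsection{Proof of Lemma \ref{L:form}}
If the support of $m$ precedes that of $m'$, then $\la m,m'\ra$ is the inner product of their contents. The words $h_j$ and $\bar h_j$ have content $\gamma_j=\varepsilon_{k+1-j}-\varepsilon_{k+j}$, and these roots are pairwise orthogonal. The word $h'$ has content
\[
(\varepsilon_{k+1}+\cdots+\varepsilon_{2k})-(\varepsilon_{2k+1}+\cdots+\varepsilon_{3k}),
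\]
whose inner product with each $\gamma_j$ is $-1$. Hence
\[
\la a_j,a_l\ra=\la\bar a_j,\bar a_l\ra=0,\qquad\la a_j,\bar a_l\ra=2\delta_{jl},\qquad\la a_j,b\ra=-1,\qquad\la\bar a_j,b\ra=1 .
\]
This gives $\la m_S,b\ra=2|S|-k$. It also shows that the vectors $\bar a_j-a_j$ are pairwise orthogonal for $\la\cdot,\cdot\ra$, and that $\la m_\emptyset,\bar a_j-a_j\ra=2-1-1=0$. Since $m_S=m_\emptyset+\sum_{j\in S}(\bar a_j-a_j)$, the lemma follows. \qed

\end{document}
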